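\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\ddb{i\partial\bar\partial}
\def\cX{{\cal X}}
\def\cZ{{\cal Z}}
\def\cM{\overline{\cal M}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\CAP{{\rm Cap}}
\def\rcap{{\rm cap}}
\def\e{\epsilon}
\def\om{\omega}
\def\vp{\varphi}

\begin{document}

\begin{center}
{\Large\bf K\"ahler-Einstein Metrics and the\\[4pt] Schoen-Wolpert-Yau Inequalities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The eigenvalue estimates of Schoen, Wolpert and Yau for hyperbolic surfaces are extended to compact K\"ahler-Einstein manifolds of negative scalar curvature in all dimensions. For fixed dimension and volume, the $k$-th eigenvalue of the Laplacian is comparable to the reciprocal of the logarithmic distance, in moduli space, to the stable varieties with more than $k$ irreducible components. In particular there is a uniform gap after a bounded number of eigenvalues. Sets of small volume are also shown to satisfy a uniform linear isoperimetric inequality. Both results rest on a gradient estimate for the potential which remains valid where the metrics collapse.
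\end{abstract}

\section{Introduction}

By the theorem of Aubin \cite{Au} and Yau \cite{Y1}, a projective manifold with ample canonical bundle carries a unique K\"ahler metric with $Ric(\om)=-\om$. In dimension one this is the hyperbolic metric, and the bottom of its spectrum is described by a classical theorem of Schoen, Wolpert and Yau \cite{SWY}. On a surface of genus $g$, the eigenvalue $\lambda_k$ with $k\le 2g-3$ is comparable to the least total length of a system of disjoint simple closed geodesics cutting the surface into $k+1$ pieces, while $\lambda_{2g-2}$ is bounded away from $0$. The constants depend only on $g$. The proof relies on the collar lemma, which describes completely the regions where the metric collapses.

\smallskip
In higher dimensions, the moduli space is compactified by the stable varieties of Koll\'ar, Shepherd-Barron and Alexeev \cite{Ko2}. J. Song \cite{So} and Song, Sturm and Wang \cite{SSW} have shown that the K\"ahler-Einstein metrics converge, in the pointed sense, to the singular metrics of Berman and Guenancia \cite{BG}. There is however no collar lemma. The diameter and the curvature can both be unbounded, and the model metrics of Tian \cite{Ti} and Ruan \cite{Ru} apply only to special degenerations. The convergence theorems thus leave open whether the collapsing regions can carry arbitrarily many small eigenvalues. For metrics induced by a fixed ambient metric on a one-parameter family, the small eigenvalues have been counted by Yoshikawa \cite{Yo}, and their size has been found by Dai and Yoshikawa \cite{DY} and J. Cao \cite{Cao}. The case of K\"ahler-Einstein metrics of general type is raised in \cite[Remark 3.10]{Cao}. Our purpose is to prove the full analogue of the theorem of \cite{SWY}, including the gap, with constants which are uniform over the moduli space.

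\smallskip
To state it, fix $n\geq2$ and $V>0$, and let $\cM$ be the projective moduli space of stable varieties of dimension $n$ with $K^n=V$. Let $d$ be the distance on $\cM$ given by a projective embedding. For $k\ge1$, the varieties with more than $k$ irreducible components form a subset $\cZ_k$, which is Zariski closed because stable varieties are reduced. For a smooth $X$ in $\cM$ we set
\begin{equation}
L_k(X)=\max\{1,\,-\log d([X],\cZ_k)\},
\end{equation}
with $L_k=1$ if $\cZ_k$ is empty. Let $0=\lambda_0(X)<\lambda_1(X)\le\cdots$ be the eigenvalues of the Laplacian on functions for the K\"ahler-Einstein metric of $X$.

\begin{theorem}\label{main}
For each $k\ge1$ there is a constant $C=C(n,V,k)$ such that every projective manifold $X$ of dimension $n$ with $K_X$ ample and $K_X^n=V$ satisfies
\begin{equation}
\frac{1}{C\,L_k(X)}\le\lambda_k(X)\le\frac{C}{L_k(X)}.
\end{equation}
\end{theorem}

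Another embedding of $\cM$ changes $L_k$ by a bounded factor, so the statement does not depend on this choice. By Hacon, McKernan and Xu \cite{HMX}, each component of a stable variety has volume at least some $v_n>0$. Thus $\cZ_k$ is empty for $k\ge V/v_n$, and we obtain the uniform gap
\begin{equation}\label{gap}
\lambda_k(X)\ge c(n,V)>0\qquad\hbox{for all }k\ge V/v_n.
\end{equation}
For curves, $v_1=1$ and $V=2g-2$, so (\ref{gap}) is the bound on $\lambda_{2g-2}$. Theorem \ref{main} also shows that along any sequence converging to a stable variety with $q$ components, exactly $q-1$ positive eigenvalues tend to $0$, and the others stay away from $0$.

\medskip
The geometric reason for the gap is that the collapsing regions contain no bottlenecks enclosing a small volume.

\begin{theorem}\label{iso}
There are positive constants $v$ and $C$, depending only on $n$ and $V$, such that for any $X$ as in Theorem \ref{main} and any open set $U\subset X$ with smooth boundary and ${\rm Vol}(U)\le v$,
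\begin{equation}
{\rm Vol}(U)\le C\,{\rm Area}(\partial U).
\end{equation}
\end{theorem}

\medskip
The proofs go as follows. Write $\om=\chi+\ddb\vp$, where $\chi$ is a Fubini-Study metric. The potential $\vp$ is not uniformly bounded, but we show that $\chi\le C\om$ and $|\nabla\vp|_\om\le C$. Then $\om^n-\chi^n$ has a bounded primitive, as in Gromov's theory of K\"ahler hyperbolicity \cite{Gr}, and both theorems reduce to questions about projective submanifolds. The gradient estimate requires a barrier which agrees with $\vp$ up to a bounded error. The bounds of Di Nezza, Guedj and Guenancia \cite{DGG}, and their refinements on stable varieties by R. Tang \cite{Ta}, leave an unbounded error in general, so we have to construct this barrier. We do so by computing the capacities of logarithmic boxes in a semistable model. The lower bound for $\vp$ then follows by Ko\l odziej's method \cite{Kol}. The upper bound uses Schumacher's positivity theorem \cite{Sch}, and a Harnack inequality derived from Koll\'ar's theory of log canonical centers \cite{Ko1}.

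\section{$C^0$ and $C^1$ estimates in stable families}

We begin with the families to be considered. Let $f:\cX\to B$ be a stable family of relative dimension $n$ over a connected projective manifold of dimension $r$. Assume that $f$ is smooth over $B^\circ=B\setminus\Delta$, where $\Delta$ has simple normal crossings, and set $\cX^\circ=f^{-1}(B^\circ)$. Then $\cX$ is normal and $(\cX,f^*\Delta)$ is log canonical \cite[Chapter 4]{Ko2}. We call the family {\it prepared} if there are a projective manifold $Y$, a simple normal crossing divisor $E=\sum E_i$, and a birational morphism $\pi:Y\to\cX$ embedding $Y\setminus E$ as an open subset of $\cX^\circ$, such that $g=f\circ\pi$ is semistable. This means that in suitable local coordinates, $E$ and $\Delta$ are unions of coordinate hyperplanes and $g$ is given by
\begin{equation}\label{ss}
t_a=\prod_{i\in J_a}z_i,\qquad a=1,\dots,r,
\end{equation}
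with disjoint sets $J_a$. When $\{t_a=0\}\not\subset\Delta$, the set $J_a$ consists of one index, whose hyperplane is not in $E$.

Every subvariety of $\cM$ has a generically finite cover carrying a stable family. If the general fiber is smooth, the family becomes prepared after a further alteration of the base, by toroidalization and semistable reduction \cite{ADK,ALT}. By Noetherian induction, every $X$ in Theorem \ref{main} is a fiber $X_t$, $t\in B^\circ$, of one of finitely many prepared families. We may therefore fix one such family. From now on, $C$ and $c$ are positive constants independent of $t$, and distances are taken in fixed ambient metrics.

Choose $A$ ample on $B$ with $K_{\cX/B}+f^*A$ ample, and embed $\cX$ in $\PP^N$ by a multiple of this bundle. Let $\chi$ be the corresponding multiple of the Fubini-Study form, and let $\om_A>0$ be a curvature form of $A$. A metric on $K_{\cX/B}$ with curvature $\chi-f^*\om_A$ defines volume forms $\Omega_t$ on the fibers. The K\"ahler-Einstein metric of $X_t$ is $\om=\chi+\ddb\vp$, where
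\begin{equation}\label{MA}
(\chi+\ddb\vp)^n=e^{\vp}\Omega_t.
\end{equation}
By \cite{Sch}, the metric on $K_{\cX^\circ/B^\circ}$ defined by the K\"ahler-Einstein volume forms has semipositive curvature. Hence $\vp$ is $\chi$-plurisubharmonic on the total space $\cX^\circ$. Since $\int e^\vp\Omega_t$ is constant, the mean value inequality on the fibers bounds $\vp$ from above near any point of $\cX$ where $f$ is smooth. The remaining points have codimension at least $2$ in the normal variety $\cX$. Thus $\vp$ extends to a $\chi$-psh function on $\cX$, and $\vp\le C$.

Next we define the barrier. Write
\begin{equation}\label{disc}
K_Y+E=\pi^*(K_\cX+f^*\Delta)+\sum a_iE_i,\qquad a_i\ge0.
\end{equation}
A {\it stratum} is $Y$ or a component of an intersection of some of the $E_i$. It is an {\it lc stratum} if all these $E_i$ have $a_i=0$. For a stratum $S$, set
\[
\mu(S)=n-\dim\pi(S)+\dim g(S),\qquad \nu(S)=n-\dim S+\dim g(S).
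\]
By (\ref{ss}), the map $S\to g(S)$ is flat. It is smooth over the complement in $g(S)$ of the smaller strata of $\Delta$. Since intersection numbers are constant in flat families, every fiber $S_b$ satisfies
\begin{equation}\label{dim}
\dim S_b=n-\nu(S),\qquad \dim\pi(S_b)\le n-\mu(S),
\end{equation}
and over that complement each component of $S_b$ has an image of dimension exactly $n-\mu(S)$. In particular $\mu$ and $\nu$ can only increase on passing to a smaller stratum.

For $1\le j\le n$, we say that $S$ has {\it type $j$} if $\mu(S)\ge j$, and {\it type $n+j$} if $\nu(S)\ge j$. A stratum can have several types, and they are inherited by its substrata. Let $W_j\subset f^{-1}(\Delta)$ be the union of the images of the lc strata of type $j$. Take homogeneous polynomials $s_\alpha$ of equal degree defining $W_j$, with $\sum|s_\alpha|^2\le1$ in the Fubini-Study norm, and put $\ell_j=1-c\log\sum|s_\alpha|^2$. If $W_j$ is empty, put $\ell_j=1$. For $c$ small,
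\begin{equation}\label{ell}
\ell_j\ge1,\qquad \ddb\ell_j\le\frac{\chi}{4n},\qquad \ell_j\asymp 1+\log^+\frac1{d(\cdot,W_j)},
\end{equation}
the last relation being \L ojasiewicz's inequality.

\begin{lemma}\label{C0}
Let $\hat\vp=-\sum_{j=1}^{2n}\log\ell_j$. Then $|\vp-\hat\vp|\le C$ on $\cX^\circ$.
\end{lemma}

The proof has four parts:
\begin{enumerate}
\item We show that from a point over $W_j$, one can reach an lc stratum of type $j$ by moving in a fiber of $\pi$.
\item We compute the volume and the capacity of logarithmic boxes in $X_t$.
\item We prove a Harnack inequality, which transfers a lower bound at any point to a box of nearly maximal volume.
\item We compare volume and capacity in the equation (\ref{MA}).
\end{enumerate}

\subsection{Log canonical strata}

\begin{lemma}\label{strata}
Let $S$ be an lc stratum and let $x\in W_j$. Then each connected component $F$ of $S\cap\pi^{-1}(x)$ meets an lc stratum $S'\subset S$ of type $j$.
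\end{lemma}

{\it Proof.} Let $p:\cX'\to\cX$ be a dlt modification of $(\cX,f^*\Delta)$. We count the whole space as an lc center. We use the following results of Koll\'ar \cite[4.16, 4.40--4.42]{Ko1}. The lc centers of $\cX'$ are normal. The point $x$ lies in a unique minimal lc center $Z$ of $\cX$. There is an integer $m$, depending only on $x$, such that for any lc center $T$ of $\cX'$, each connected component of $T\cap p^{-1}(x)$ meets an lc center $T'\subset T$ of codimension $m$ in $\cX'$ with $p(T')=Z$.

To transfer this to $Y$, take a log resolution $Y'$ dominating $Y$ and $\cX'$. On each of the three models, the quasi-monomial valuations of log discrepancy zero form a complex of simplicial cones indexed by the lc strata. The dimension of a cone is the codimension of its stratum, and the complex of $Y'$ subdivides the other two (see \cite{JM,dFKX}). Choose an lc stratum $\tilde S$ of $Y'$ mapping onto $S$, and let $T$ be its image in $\cX'$. A valuation in the cone of $\tilde S$ with rationally independent weights has residue field $\CC(\tilde S)$. It is also monomial at the generic point of $T$, so $\CC(\tilde S)$ is purely transcendental over $\CC(T)$. As $T$ is normal, $\tilde S\to T$ has connected fibers.

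Let $\tilde F$ be a connected component of the fiber of $\tilde S$ over $x$ which maps into $F$. It is then the full preimage of a component of $T\cap p^{-1}(x)$. Choose $T'$ as above meeting this component. The cone of $\tilde S$ lies in the cone of $T'$, so it is a face of an $m$-dimensional cone in the subdivision of the latter. The corresponding stratum $\tilde S'\subset\tilde S$ maps onto $T'$, and hence meets $\tilde F$. Its image $S'\subset S$ is an lc stratum meeting $F$, with $\pi(S')=Z$ and codimension at least $m$. The codimension is exactly $m$, because the interior of the cone of $S'$ is covered by cones of lc centers of $\cX'$ dominating $Z$, and these have dimension at most $m$.

Thus $\mu(S')$ and $\nu(S')$ depend only on $x$. Applying the same construction to an lc stratum of type $j$ whose image contains $x$, we see that $S'$ has type $j$. Q.E.D.

\subsection{Capacity estimates on boxes}

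Fix finitely many charts (\ref{ss}), each defined near the closed unit polydisc, such that the polydiscs of radius $1/32n$ cover $Y$. We take them so small that the image of each under $\pi$ lies in the ball of radius $1/4$ of a unitary affine chart $\CC^N\subset\PP^N$.

Let $y\notin E$ be a point of a chart with all $|z_i(y)|\le1/16n$, and let $t=g(y)$. Call $z_i$ a boundary coordinate if $\{z_i=0\}\subset E$. Put $\xi_i=-\log|z_i(y)|$ for these, and $\xi_i=1$ for the others. From each $J_a$ discard one index with the largest $\xi_i$. The remaining $n$ coordinates are coordinates on the fiber, and we call them free. The {\it box} $Q=Q(y)\subset X_t$ is defined by the following conditions on the free coordinates:
\[
\big|\log|z_i|+\xi_i\big|\le\frac{\xi_i}{8n}\quad\hbox{(boundary coordinates)},\qquad |z_i-z_i(y)|\le\frac1{8n}\quad\hbox{(others)}.
\]
We write $2Q$ for the set obtained by doubling the right hand sides. On $2Q$, every boundary coordinate, free or not, satisfies $\frac34\xi_i\le-\log|z_i|\le\frac54\xi_i$. The {\it logarithmic coordinates} are the free coordinates, with $z_i$ replaced by $\log z_i$ for the boundary ones. We denote Lebesgue measure in these coordinates by $|\cdot|$.

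Let $\rho_j=\rho_j(y)$ be the largest $\rho$ such that the stratum cut out by the boundary coordinates with $\xi_i\ge\rho$ has type $j$. If there is none, let $\rho_j=1$. Let $\sigma(y)$ be the maximum of $1$ and the $\xi_i$ with $a_i>0$. If $\rho_j>\sigma$, the stratum in question is lc, and $\pi(y)$ is within $Ce^{-\rho_j}$ of $W_j$. Hence
\begin{equation}\label{rho}
\rho_j(y)\le C\sigma(y)\,\ell_j(\pi(y)).
\end{equation}
For the strata just considered, $\nu$ is the number of vanishing free coordinates. So $\rho_{n+1},\dots,\rho_{2n}$ are the $\xi_i$ of the free coordinates in decreasing order. Together with (\ref{disc}), this gives, for Borel sets $K\subset Q$,
\begin{equation}\label{vol}
|Q|\asymp\rho_{n+1}\cdots\rho_{2n},\qquad e^{-C\sigma}|K|\le\Omega_t(K)\le Ce^{-c\sigma}|K|.
\end{equation}

If $v\le0$ is psh in the interior of $2Q$ and $\sup_Qv\ge-1$, then
\begin{equation}\label{skoda}
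|Q\cap\{v\le-s\}|\le Ce^{-cs}|Q|.
\end{equation}
Indeed, substitute $z_i=z_i(y)e^{\xi_i\zeta_i}$ in the free boundary coordinates and $z_i=z_i(y)+\zeta_i$ in the other free coordinates. Then $Q$ is the image of a fixed compact set, on which $|{\rm Im}\,\zeta_i|\le\pi$, and its normalized measure is comparable to the image of Lebesgue measure. So (\ref{skoda}) is the uniform exponential integrability of a compact family of psh functions. Logarithmic coordinates are used in a similar way by Y. Li \cite{Li}.

We write $\rcap(K,U)$ for the relative capacity of Bedford and Taylor \cite{BT}.

\begin{lemma}\label{image}
Let $G=(G_1,\dots,G_n)$ be holomorphic near the closed unit ball $\bar{\mathbb B}\subset\CC^n$, with $|G_k|\le1/2$. Let $1\le\beta_1\le\dots\le\beta_n$, and assume that $|dG_1\wedge\dots\wedge dG_k|(0)\ge e^{-\beta_k}$ for all $k$. Then
\[
\rcap(G(\bar{\mathbb B}),\DD^n)\ge\frac{c(n)}{\beta_1\cdots\beta_n}.
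\]
\end{lemma}

{\it Proof.} After a rotation, $|\partial_1G_1(0)|\ge e^{-\beta_1}$. The map $w\mapsto(G_1(w)-G_1(0),w_2,\dots,w_n)$ then has an inverse $\Theta$ on the polydisc of radius $2\delta$, where $\delta=ce^{-2\beta_1}$. This settles the case $n=1$, and we proceed by induction.

Put $H(\zeta)=G(\Theta(\delta\zeta))$, so that $H_1=G_1(0)+\delta\zeta_1$. Let $d'$ be the differential in $\zeta_2,\dots,\zeta_n$. For $k\geq 2$, the function $\log|d'H_2\wedge\dots\wedge d'H_k|(\zeta_1,0)$ is subharmonic in $\zeta_1$, at most $C$, and at least $-C\beta_k$ at $0$. So all these functions are at least $-C'\beta_k$ on a common subset of $\DD$ of area $1$. Let $K=G(\bar{\mathbb B})$. By induction, the slices $K_a$ of $K$ over a set of $a\in\DD$ of area $\delta^2$ have capacity at least $\kappa=c/(\beta_2\cdots\beta_n)$.

Let $h$ be the relative extremal function of $K$ in $\DD^n$. By \cite[Theorem 3.1]{ACKPZ}, the partial energy
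\[
{\cal E}(a)=\int_{\DD^{n-1}}h(a,\cdot)\,(dd^ch(a,\cdot))^{n-1}
\]
is a Green potential on $\DD$ of total mass $\rcap(K,\DD^n)$. By \cite[Lemma 2.2]{ACKPZ}, we have ${\cal E}(a)\le-\rcap(K_a,\DD^{n-1})$ for almost all $a$. The area estimate for sublevel sets of Green potentials \cite[(1.1)]{ACKPZ} now gives $\delta^2\le4\pi\exp(-2\kappa/\rcap(K,\DD^n))$, which is the desired bound. Q.E.D.

\medskip
For $K\subset X_t$, let $\CAP(K)$ be the supremum of $\int_K(\chi+\ddb w)^n$ over all $\chi$-psh functions $w$ on $X_t$ with $-1\le w\le0$.

\begin{lemma}\label{box}
For every box $Q$ and every Borel set $K\subset Q$,
\begin{equation}\label{capbox}
\CAP(Q)\le\frac{C}{\rho_1\cdots\rho_n},\qquad \frac{|K|}{|Q|}\le C\big(\rho_1\cdots\rho_n\,\CAP(K)\big)^2.
\end{equation}
\end{lemma}

{\it Proof.} For $j\le n$ with $\rho_j>1$, the box lies within $Ce^{-\rho_j/2}$ of the image $Z_j$ of a stratum of type $j$. Put $Z_j=\emptyset$ if $\rho_j=1$. Fix $b\in B$. By (\ref{dim}), $\dim(Z_j\cap X_b)\le n-j$. We can therefore choose successively homogeneous polynomials $s_1,\dots,s_n,s_0$ of one large degree, with $s_j=0$ on $Z_j$ and with no common zero on $X_b$. They define finite maps $X_t\to\PP^n$ of fixed degree for $t$ near $b$. Finitely many choices suffice for all $t$ and all strata.

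On $Q$ we have $|s_j|\le Ce^{-\rho_j/2}\max_l|s_l|$. Consider the part of $Q$ where $|s_l|$ is largest. It is empty unless $l=0$ or $\rho_l\le C$. In the affine chart $s_l\ne0$, it maps into a polydisc of radii at most $1$, whose capacity relative to the polydisc of radius $3$ is at most $C/(\rho_1\cdots\rho_n)$. Taking preimages multiplies relative capacity by the degree, and $\chi$ has a uniformly bounded potential on the preimage of the larger polydisc. This proves the first inequality.

For the second, let $U$ be the intersection of $X_t$ with the unit ball of the affine chart $\CC^N$. We claim that
\begin{equation}\label{caplow}
\rcap(Q,U)\ge\frac{c}{\rho_1\cdots\rho_n}.
\end{equation}
The coordinate vector fields $D_1,\dots,D_n$ of the logarithmic coordinates extend holomorphically to the whole chart of $Y$. Let ${\cal J}_k$ be the vector of $k\times k$ minors of the matrix $(D_i\pi_l)$. Consider a stratum $S=\{z_i=0,\ i\in I\}$ with $\mu(S)\le n-k$, and a point of $S$ on no further component of $E$. The $D_i$ span the tangent space there to the fiber of $S\to g(S)$, and $\pi$ has generic rank at least $k$ on each component of this fiber. So some derivative $D^\alpha{\cal J}_k$ is nonzero at that point. By Noetherianity and the Nullstellensatz, there is an $m$ with $\max_{|\alpha|\le m}|D^\alpha{\cal J}_k|\ge c\prod|z_i|^m$ on $S$, the product being over the boundary coordinates not in $I$.

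Let $M$ be a large constant and $j=n+1-k$. There is a $\rho\in[\rho_j,M^{n+r}\rho_j]$ such that no $\xi_i$ lies in $(\rho,M\rho]$. The stratum given by $I=\{i:\xi_i>\rho\}$ does not have type $j$, so the preceding estimate applies to it. Comparing $y$ with its projection to this stratum, we find
\[
\max_{|\alpha|\le m}|D^\alpha{\cal J}_k|(y)\ge ce^{-m(n+r)\rho}-Ce^{-M\rho}\ge e^{-C\rho_{n+1-k}}.
\]
By Cauchy's estimates, $\sup|{\cal J}_k|\ge e^{-C\rho_{n+1-k}}$ on a ball of small fixed radius about $y$ in the logarithmic coordinates. Since $\log|{\cal J}_k|$ is psh and bounded above, its $L^1$ norm on this ball is at most $C\rho_{n+1-k}$. Hence there is one point of the ball where $|{\cal J}_k|\ge e^{-C\rho_{n+1-k}}$ for all $k$. The singular value decomposition of $d\pi$ at this point gives orthonormal linear functions $G_1,\dots,G_n$ on $\CC^N$ with $|dG_1\wedge\dots\wedge dG_k|\ge c|{\cal J}_k|$ there. Now $G$ maps $U$ to $\DD^n$, and pulling back psh functions shows that $\rcap(Q,U)\ge\rcap(G(Q),\DD^n)$. So (\ref{caplow}) follows from Lemma \ref{image}.

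We may assume that $K$ is compact with $|K|>0$. Following Alexander and Taylor \cite{AT}, let $h$ be its relative extremal function in $U$, and write $\sup_Qh=-\theta<0$. Since $h/\theta\le-1$ on $Q$, the comparison principle gives $\theta^n\rcap(Q,U)\le\rcap(K,U)$. Since $h=-1$ almost everywhere on $K$, (\ref{skoda}) applied to $h/\theta$ gives
\[
|K|\le Ce^{-c/\theta}|Q|\le C\theta^{2n}|Q|.
\]
Finally $\rcap(K,U)\le C\,\CAP(K)$. To see this, let $w$ be psh on $U$ with $-1\le w\le0$, and let $\zeta$ be the coordinate on $\CC^N$. Then $\max\{w,4|\zeta|^2-2\}$ equals $w$ near $K$, and a fixed cutoff extends it to a uniformly bounded $C\chi$-psh function on $X_t$. Q.E.D.

\subsection{A Harnack inequality}

The estimates of this subsection are analytic relatives of Izumi's theorem \cite{Iz}.

\begin{lemma}\label{osc}
Let $F\subset\PP^l$ be a connected algebraic set whose components have total degree at most $q$, and let $R\ge1$. Let $w$ be a bounded $\om_{FS}$-psh function on $F$, with $|w(y)-w(y')|\le1$ whenever $d(y,y')\le e^{-R}$. Then ${\rm osc}_Fw\le C(l,q)R$.
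\end{lemma}

{\it Proof.} We may assume that $F$ is irreducible, of degree $q$ and dimension $k\ge1$. By compactness of the Chow variety, there is a linear projection $p:F\to\PP^k$ whose center has distance at least $c$ from $F$. Then $\om_{FS}=p^*\om_{FS}+\ddb\theta$ on $F$, with $\theta$ uniformly bounded and Lipschitz. Let $w_1(z)\ge\dots\ge w_q(z)$ be the values of $w+\theta$ on $p^{-1}(z)$, counted with multiplicity.

Off the branch locus, $u_j=w_1+\dots+w_j$ is a maximum of sums over $j$ sheets. It therefore agrees there with a $j\om_{FS}$-psh function on $\PP^k$, and so $\sup_{B(z,\delta)}u_j\ge\sup u_j-C\log(1/\delta)$ for $\delta\le1/2$, the suprema being taken off the branch locus. The points of $p^{-1}(z)$ are given by roots of monic polynomials with bounded coefficients, so the fiber is a uniformly H\"older continuous function of $z$. Thus $u_j$ varies by at most $C$ on balls of radius $e^{-CR}$. It follows that each $u_j$, and hence each $w_j$, has oscillation at most $CR$.

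The values of $w$ thus lie in $q$ intervals of length $CR$. Since $F$ is connected, the set of values has no gap longer than $1$. Q.E.D.

\medskip
Let $Y=S_0\supset S_1\supset\dots\supset S_m$ be strata, and let $T_1\ge\dots\ge T_m\ge R$. For $y\in S_m$ and $a>0$, put
\[
P(y,a)=\{y'\in Y:\ d(y',y)\le e^{-aR},\ \ d(y',S_k)\le e^{-aT_k}\ \hbox{ for }1\le k\le m\}.
\]

\begin{lemma}\label{transport}
There are constants $R_0$ and $C$ with the following property. Let $R\ge R_0$, let $F$ be a connected component of a fiber of $\pi|_{S_m}$, and let $v\le0$ be psh near $\bigcup_{y\in F}P(y,1)$. Then for all $y,y'\in F$,
\[
1-\sup_{P(y',2)}v\le C\big(1-\sup_{P(y,4)}v\big).
\]
\end{lemma}

{\it Proof.} We may assume $v\not\equiv-\infty$. Let $s\in S_m$ be within $e^{-2R}$ of $F$ and lie in the polydisc of radius $1/2$ of a chart $\alpha$. For $a\ge3/2$, consider the coordinate polydisc centered at $s$, with radius $e^{-aT_k}$ in the coordinates vanishing on $S_k$ but not on $S_{k-1}$, and radius $e^{-aR}$ in the others. Let $M_\alpha(s,a)\le0$ be the supremum of $v$ on it. This function is psh in $s$, and convex and decreasing in $a$. Hence for $2\le a\le a'$,
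\begin{equation}\label{convex}
1-M_\alpha(s,a')\le\frac{a'-3/2}{a-3/2}\,\big(1-M_\alpha(s,a)\big).
\end{equation}
If $d(s,s')\le e^{-3R}$, the polydisc with parameters $(s,3)$ in the chart $\alpha$ lies in the one with parameters $(s',3-C/R)$ in a chart $\beta$. By (\ref{convex}), the psh functions $w_\alpha=-R\log(1-M_\alpha(\cdot,3))$ then satisfy $|w_\alpha(s)-w_\beta(s')|\le C_1$.

We patch them together as in \cite{BK}. Let $\theta_\alpha$ be fixed cutoff functions, supported in the polydiscs of radius $1/4$ and equal to $1$ on those of radius $1/32n$. Then $w=\max_\alpha(w_\alpha+2C_1\theta_\alpha)$ is $C\om_{FS}$-psh near $F$ in $S_m$, for a fixed projective embedding of $Y$, and $|w-w_\alpha|\le C$. The fibers of $\pi|_{S_m}$ have bounded degree, so ${\rm osc}_Fw\le CR$ by Lemma \ref{osc}. Thus the numbers $1-M_\alpha(y,3)$, $y\in F$, are all comparable. The polydisc with parameters $(y,3)$ lies between $P(y,4)$ and $P(y,2)$, and the lemma follows. Q.E.D.

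\begin{lemma}\label{harnack}
There are constants $\e\in(0,1)$ and $C$ with the following property. For $x\in\cX^\circ$, set
\[
R_j=\ell_j(x),\qquad D(x)=\{\ell_j>\e R_j\ \hbox{ for all }j\}\subset\cX.
\]
If $v$ is $\chi$-psh on $\cX$ and $v\le0$ on $D(x)$, then there is a box $Q(y)$, possibly in another fiber, such that for all $j$,
\[
\sigma(y)\le C,\qquad \rho_j(y)\ge R_j/C,\qquad \ell_j\ge2\e R_j\ \hbox{ on }2Q(y),\qquad 1-v(y)\le C(1-v(x)).
\]
\end{lemma}

{\it Proof.} The argument takes place over a ball about $x$ on which $\chi$ has a bounded negative potential. Adding this potential and pulling back to $Y$, we may assume that $v$ is psh.

Arrange the $R_j$ in decreasing order as $T_l=R_{j_l}$. Let $T_1,\dots,T_q$ be those which exceed a large constant $R_*$. Put $S_0=Y$, choose $y_0\in\pi^{-1}(x)$, and put $P_0=\{y_0\}$ and $b_0=1$. For $1\le l\le q$ we construct a constant $b_l>0$, an lc stratum $S_l\subset S_{l-1}$ of type $j_l$, and a point $y_l\in S_l$, such that
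\begin{equation}\label{induct}
d(\pi(y_l),x)\le e^{-b_lT_l},\qquad 1-\sup_{P_l}v\le C(1-v(x)),
\end{equation}
where
\[
P_l=\{d(\cdot,y_l)\le e^{-b_lT_l},\ \ d(\cdot,S_k)\le e^{-b_lT_k}\ \hbox{ for }1\le k\le l\}.
\]
The $b_l$ will depend only on the family. We choose $R_*$ after them, and $\e$ last.

Suppose that $y_{l-1}$ has been found. Its image is within $e^{-cT_l}$ of $W_{j_l}$. By \L ojasiewicz's inequality on $S_{l-1}$, there is a point $y'\in S_{l-1}\cap\pi^{-1}(W_{j_l})$ within $e^{-c'T_l}$ of $y_{l-1}$. Let $F$ be the connected component through $y'$ of the fiber of $\pi|_{S_{l-1}}$. By Lemma \ref{strata}, $F$ contains a point $y_l$ of an lc stratum $S_l\subset S_{l-1}$ of type $j_l$.

Set $b_l=\min(c',b_{l-1})/5$. We apply Lemma \ref{transport} to $S_0\supset\dots\supset S_{l-1}$, with the weights $b_lT_k$ and with $R=b_lT_l$. For $y\in F$, the image of $P(y,1)$ is within $Ce^{-b_lT_k}$ of $W_{j_k}$ for $k<l$, and within $Ce^{-b_lT_l}$ of $x$. By (\ref{ell}) it lies in $D(x)$ when $\e$ is small, so the lemma does apply. Since $P_{l-1}\subset P(y',4)$, $P(y_l,2)\subset P_l$ and $\pi(y_l)=\pi(y')$, we obtain (\ref{induct}).

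Now take a chart in which all $|z_i(y_q)|\le1/32n$. Consider the polydisc centered at $0$ with radius $e^{-b_qT_k/2}$ in the coordinates vanishing on $S_k$ but not on $S_{k-1}$, and radius $1/16n$ in the others. It contains $P_q$. By the maximum principle, its distinguished boundary contains a point $y$ with $v(y)\ge\sup_{P_q}v$. Clearly $y\notin E$, and $\sigma(y)\le C$ because $S_q$ is lc. For $k\le q$ we have $\rho_{j_k}(y)\ge b_qT_k/2$, and $2Q(y)$ lies within $Ce^{-b_qT_k/4}$ of $W_{j_k}$. For the remaining indices $R_j\le R_*$, and the assertions hold once $2\e R_*\le1$. Q.E.D.

\subsection{The $C^0$ estimate}

We can now prove Lemma \ref{C0}. Put $u=\vp-\hat\vp$.

\medskip
{\it The upper bound.} Let $x\in\cX^\circ$ and $A_0=2n\log(1/\e)$, so that $\hat\vp\le\hat\vp(x)+A_0$ on $D(x)$. If some $x'\in D(x)\cap\cX^\circ$ has $\vp(x')>\vp(x)+A_0$, then $u(x')>u(x)$, and we replace $x$ by $x'$. Since $\vp$ is bounded above, this process stops. It thus suffices to bound $u(x)$ when $v=\vp-\vp(x)-A_0$ is nonpositive on $D(x)$.

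Let $Q\subset X_t$ be the box given by Lemma \ref{harnack}. By (\ref{skoda}), applied after adding a potential of $\chi$, there is a constant $M>0$ such that $K=Q\cap\{v\ge-M\}$ has $|K|\ge|Q|/2$. By (\ref{MA}) and (\ref{vol}),
\begin{equation}\label{masslow}
\int_K\om^n\ge c\,e^{\vp(x)}R_{n+1}\cdots R_{2n}.
\end{equation}
On the other hand, $\Psi=1+\max_j(-\ell_j/\e R_j)$ is $C\chi$-psh. It satisfies $\Psi\le1$, $D(x)=\{\Psi<0\}$, and $\Psi\le-1$ on $Q$. Define $w$ on $X_t$ to be $\max\{v,2M\Psi,-2M\}$ on $D(x)$, and $2M\Psi$ elsewhere. Then $w$ is $C\chi$-psh, $|w|\le2M$, and $w=v$ near $K$. Hence, by Lemma \ref{box},
\[
\int_K\om^n\le C\,\CAP(Q)\le\frac{C}{R_1\cdots R_n}.
\]
Together with (\ref{masslow}), this says that $u(x)\le C$.

\medskip
{\it The lower bound.} Fix $t\in B^\circ$, let $x$ be a minimum point of $u$ on $X_t$, and put $R_j=\ell_j(x)$. By (\ref{ell}), the function
\[
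\psi=\hat\vp(x)+\sum_j(1-\ell_j/R_j)
\]
is $\frac12\chi$-psh. Moreover $\hat\vp-\psi=\sum_j\big(\ell_j/R_j-1-\log(\ell_j/R_j)\big)\ge0$. For $0<s\le1$, the open sets $U_s=\{\vp<\psi+u(x)+s\}\subset X_t$ contain $x$. On $U_1$ we have $\hat\vp-\psi<1$, so that $\ell_j\asymp R_j$ and $\vp\le\vp(x)+C$ there.

Put $\Lambda=R_1\cdots R_n$. We claim that for Borel sets $K\subset U_1$,
\begin{equation}\label{volcap}
\int_K\om^n\le Ce^{u(x)}\Lambda^{-1}\min\{1,(\Lambda\,\CAP(K))^2\}.
\end{equation}
In each chart, and for each choice of the free coordinates, group the possible centers $y\in X_t$ into cells on which each free $\xi_i$ lies between two given consecutive powers of $1+1/8n$. A cell lies in the box centered at any of its points. For each cell meeting $U_1$, choose one box with center in $U_1$. These boxes cover $U_1$ up to a null set. Those with $m\le\sigma<m+1$ have $\rho_j\le CmR_j$, by (\ref{rho}). Summing geometric series, we find that their measures $|Q|$ add up to at most $Cm^nR_{n+1}\cdots R_{2n}$. By (\ref{vol}) and Lemma \ref{box},
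\[
\Omega_t(K)\le C\sum_{m\ge1}e^{-cm}m^{3n}\,R_{n+1}\cdots R_{2n}\,\min\{1,(\Lambda\,\CAP(K))^2\}.
\]
Multiplying by $e^{\vp(x)}=e^{u(x)}/(R_1\cdots R_{2n})$ gives (\ref{volcap}).

The rest is Ko\l odziej's iteration \cite{Kol}. Let $0<s,s'\le1/2$, and let $w$ be $\chi$-psh with $-1\le w\le0$. The set $\{\vp<\psi+u(x)+s+s'(1+w)\}$ lies between $U_s$ and $U_{s+s'}$. The comparison principle on this set shows that $(s')^n\CAP(U_s)\le\int_{U_{s+s'}}\om^n$. With $\kappa(s)=(\Lambda\,\CAP(U_s))^{1/n}$ and $B_0=Ce^{u(x)/n}$, we get
\[
s'\kappa(s)\le B_0\min\{1,\kappa(s+s')^2\}.
\]
The numbers $\kappa_i=\kappa(\frac14+2^{-i-2})$ thus satisfy $\kappa_0\le2B_0$ and $\kappa_{i+1}\le2^{i+3}B_0\kappa_i^2$. If $32B_0^2\le1$, induction gives $\kappa_i\le2^{-i}/16B_0$, and so $\kappa(1/4)=0$. This is impossible, since $U_{1/4}$ is open and not empty. Hence $u(x)\ge-C$, and Lemma \ref{C0} is proved.

\subsection{The gradient estimate}

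\begin{lemma}\label{C1}
On every $X_t$ with $t\in B^\circ$, we have $\chi\le C\om$ and $|\nabla\vp|_\om\le C$. Consequently, for all Lipschitz functions $h$ on $X_t$,
\begin{align}
\int|h|\,\om^n&\le\int|h|\,\chi^n+C\int|\nabla h|_\om\,\om^n,\label{L1}\\
\int h^2\,\om^n&\le2\int h^2\,\chi^n+C\int|\nabla h|_\om^2\,\om^n.\label{L2}
\end{align}
\end{lemma}

{\it Proof.} Write $\tau={\rm tr}_\om\chi$ and $\Delta_\om={\rm tr}_\om\ddb$, and take all norms with respect to $\om$. We have $\Delta_\om\vp=n-\tau$, while (\ref{ell}) gives $\Delta_\om\hat\vp\ge-\tau/2+\sum_j|\nabla\log\ell_j|^2$. So the bounded function $u=\vp-\hat\vp$ satisfies
\begin{equation}\label{barrier}
\Delta_\om(-u)\ge\frac\tau2+\frac1{2n}|\nabla\hat\vp|^2-n.
\end{equation}
The Chern-Lu inequality \cite{Y2} for the inclusion $X_t\to\PP^N$ reads $\Delta_\om\log\tau\ge-1-C\tau$. The maximum principle for $\log\tau-A_1u$, with $A_1$ large, gives $\tau\le C$. The same inequality then gives $\Delta_\om\tau\ge c|\nabla\tau|^2-C$. As in \cite{ST}, this term absorbs the bad term in Bochner's formula
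\[
\Delta_\om|\nabla\vp|^2\ge-|\nabla\vp|^2-2|\nabla\tau|\,|\nabla\vp|\ge-2|\nabla\vp|^2-|\nabla\tau|^2.
\]
Since $|\nabla\vp|^2\le2|\nabla u|^2+2|\nabla\hat\vp|^2$, it follows from (\ref{barrier}) that
\[
\Delta_\om e^{-u}=e^{-u}\big(|\nabla u|^2-\Delta_\om u\big)\ge c|\nabla\vp|^2-C.
\]
For $A_2$ large, the function $H=|\nabla\vp|^2+A_2(\tau+e^{-u})$ therefore satisfies $\Delta_\om H\ge|\nabla\vp|^2-C$. At a maximum point of $H$ we have $|\nabla\vp|^2\le C$, and so $H\le C$ everywhere.

Finally,
\[
\om^n-\chi^n=d\Big(i\bar\partial\vp\wedge\sum_{j=0}^{n-1}\om^j\wedge\chi^{n-1-j}\Big),
\]
and the form in parentheses is now bounded with respect to $\om$. Stokes' theorem gives (\ref{L1}). Applying (\ref{L1}) to $h^2$ and using the Cauchy-Schwarz inequality gives (\ref{L2}). Q.E.D.

\section{Proof of Theorem 1}

We continue to work in one prepared family. Let $B_k\subset B$ be the set of points whose fiber has more than $k$ irreducible components. It is the preimage of $\cZ_k$ under the moduli map. By \L ojasiewicz's inequality, we may replace $L_k(X_t)$ by
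\[
L=\max\{1,-\log d(t,B_k)\}.
\]
It suffices to show that along any sequence $t\to b$, with $t\in B^\circ$ and $b\in B$, the product $\lambda_k(X_t)L$ tends neither to $\infty$ nor to $0$. We pass to subsequences freely, and omit the index of the sequence.

\medskip
{\it The upper bound.} Suppose first that $L$ is bounded. Choose $k+1$ smooth functions on $\PP^N$ with disjoint supports, each equal to $1$ near some smooth point of $X_b$. Their Dirichlet energies on $X_t$ are at most $C\int\chi\wedge\om^{n-1}\le C$. Their $L^2$ norms are at least $c$, since $\om^n\ge c\chi^n$. Hence $\lambda_k\le C$.

Suppose now that $L\to\infty$. Choose $t'\in B_k$ with $d(t,t')=e^{-L}$, and distinct components $X^0,\dots,X^k$ of $X_{t'}$. We may assume that they converge as cycles. Since $X_b$ is reduced, no two of the limits share a component. Choose a smooth point $p_j$ of $X_b$ on the limit of $X^j$, and a small neighborhood $O_j$ of $p_j$ on which $f$ is a product. There is a homogeneous polynomial $s_j$ of bounded degree and of supremum norm $1$, vanishing on $\bigcup_{l\ne j}X^l$, with $|s_j|\ge c$ on $O_j$. Indeed, we can take the equation of the cone over this cycle whose vertex is a fixed general linear space. On $O_l\cap X_t$ with $l\ne j$, we then have $|s_j|\le Ce^{-L}$.

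The function $\psi_j=\log(|s_j|^2+e^{-2L})$ is $C\chi$-psh, with oscillation at most $CL$. Integration by parts gives
\[
\int_{X_t}i\partial\psi_j\wedge\bar\partial\psi_j\wedge\om^{n-1}\le({\rm osc}\,\psi_j)\int_{X_t}(C\chi+\ddb\psi_j)\wedge\om^{n-1}\le CL.
\]
So $h_j=1+\psi_j/2L$ has energy at most $C/L$, and equals $\delta_{jl}+O(1/L)$ on $O_l\cap X_t$. These sets have volume at least $c$. The min-max principle gives $\lambda_k\le C/L$.

\medskip
{\it The lower bound.} Assume that $\lambda_kL\to0$. Let $h$ be a linear combination of the first $k+1$ orthonormal eigenfunctions, with coefficients independent of $t$ and with $\int h^2\om^n=1$. By Lemma \ref{C1},
\begin{equation}\label{small}
\int_{X_t}i\partial h\wedge\bar\partial h\wedge\chi^{n-1}=o(1/L),\qquad c\le\int_{X_t}h^2\chi^n\le C.
\end{equation}
Complex submanifolds of $\PP^N$ are minimal, so they satisfy the Sobolev inequality of Michael and Simon \cite{MS} with a uniform constant:
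\begin{equation}\label{MS}
\Big(\int|w|^{\frac{2n}{2n-1}}\chi^n\Big)^{\frac{2n-1}{2n}}\le C\int(|\nabla w|_\chi+|w|)\,\chi^n.
\end{equation}
Hence $h$ is bounded in $L^{2n/(n-1)}(\chi^n)$. Small neighborhoods of the singular set of $X_b$ meet $X_t$ in sets of small $\chi$-volume, so they carry little of $\int h^2\chi^n$. Away from them $X_t$ converges smoothly to $X_b$. By (\ref{small}), $h$ converges there in $L^2_{loc}$ to a nonzero function which is constant on each irreducible component. As the coefficients vary, the limits span a space ${\cal H}$ of dimension $k+1$.

Let $\Pi\subset\PP^N$ be a general linear space of codimension $n-1$. Since $X_b$ has normal crossings in codimension one, $\Gamma_b=X_b\cap\Pi$ is a nodal curve, and it meets every component of $X_b$. Near a node $p$, the Morse lemma with parameters presents $\cX$ as
\[
z_1z_2=\gamma_p(\zeta,t),\qquad |z_1|,|z_2|\le1,\quad \zeta\in2\DD^{n-1},
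\]
where $\gamma_p(\cdot,b)=0$ and $\Pi=\{\zeta=0\}$. Put $T_p=-\log\sup_{\DD^{n-1}}|\gamma_p(\cdot,t)|$. We may assume that for each $p$, either $T_p\le CL$ or $T_p/L\to\infty$. In the second case we call $p$ {\it long}.

Suppose that $p$ is not long. Since $\log|\gamma_p|$ is psh and negative, $\int_{\DD^{n-1}}\big|\log|\gamma_p|\big|\le CL$. For almost every $\zeta$, the corresponding slice of $X_t$ is an annulus $A_\zeta$. For $1/2\le s\le1$, the averages of $h$ over its circles $|z_1|=s$ and $|z_2|=s$ differ by at most
\[
C\,\big|\log|\gamma_p(\zeta,t)|\big|^{1/2}\Big(\int_{A_\zeta}i\partial h\wedge\bar\partial h\Big)^{1/2}.
\]
By the Cauchy-Schwarz inequality and (\ref{small}), the integral of this expression over $\zeta\in\DD^{n-1}$ tends to $0$. Thus every function in ${\cal H}$ takes the same value on the two branches at $p$. It follows that the curve $\Gamma_b'$, obtained from $\Gamma_b$ by separating the branches at the long nodes, has at least $k+1$ connected components.

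Consider the germ at $b$ of the set of parameters for which $\gamma_p$ vanishes identically in $\zeta$ at every long node. It is defined by finitely many Taylor coefficients of the $\gamma_p$. By \L ojasiewicz's inequality, it contains a point $t'$ with $d(t,t')=o(e^{-L})$. In particular $t'\notin B_k$.

On the other hand, $X_{t'}$ has normal crossings near each long node. Separating the branches of $X_{t'}\cap\Pi$ there gives a small deformation $\Gamma'_{t'}$ of $\Gamma'_b$, which has at least $k+1$ connected components as well. The preimage of $\Pi$ in the normalization of $X_{t'}$ maps continuously onto $\Gamma'_{t'}$. In each component of the normalization this preimage is connected, since the preimage of a linear space of codimension less than $n$ under a finite map from an irreducible projective $n$-fold is connected \cite[Theorem 2.1]{FL}. So $X_{t'}$ has at least $k+1$ irreducible components. This contradicts $t'\notin B_k$, and proves Theorem \ref{main}.

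\section{Proof of Theorem 2}

Again it is enough to consider the fibers of one prepared family. Let $h$ be a Lipschitz function whose support has $\om$-volume at most $v$. Since $\chi\le C\om$, the $\chi$-volume of the support is at most $Cv$. By H\"older's inequality and (\ref{MS}),
\[
\int|h|\,\chi^n\le Cv^{1/2n}\int(|\nabla h|_\chi+|h|)\,\chi^n.
\]
We fix $v$ so small that the last term can be absorbed on the left. At a given point, let $\alpha\le C$ be the smallest eigenvalue of $\chi$ with respect to $\om$. Then $|\nabla h|_\chi\le\alpha^{-1/2}|\nabla h|_\om$ and $\chi^n\le C\alpha\,\om^n$, so $|\nabla h|_\chi\,\chi^n\le C|\nabla h|_\om\,\om^n$. Combining these estimates with (\ref{L1}), we obtain
\[
\int|h|\,\om^n\le C\int|\nabla h|_\om\,\om^n.
\]
Now take $h=\min\{1,\delta^{-1}d_\om(\cdot,X\setminus U)\}$ and let $\delta\to0$. This proves Theorem \ref{iso}.

\section{Further remarks}

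The gap (\ref{gap}) does not come from a uniform Sobolev inequality for the K\"ahler-Einstein metrics, and Theorem \ref{iso} cannot be improved to one. To see this, let $X=\Sigma\times Z$, where $Z$ is a fixed canonically polarized manifold of dimension $n-1$, and $\Sigma$ is a hyperbolic surface of genus $2$ with a closed geodesic of length $l\to0$. The volume of $X$ is fixed. The surface contains a collar with metric
\[
ds^2+l^2\cosh^2s\,d\theta^2,\qquad |s|\le\log(1/l),\quad\theta\in{\mathbb R}/{\mathbb Z}.
\]
The set $U=\{|s|<1\}\times Z$ has volume and boundary area both comparable to $l$. So ${\rm Vol}(U)$ cannot be replaced in Theorem \ref{iso} by ${\rm Vol}(U)^\beta$ with $\beta<1$.

In the same example, let $2T=\log(1/l)$, and consider the functions $e^{-s/2}\sin(j\pi s/T)$, $1\le j\le k+1$, on $T\le s\le2T$, extended by zero. On their span, the Rayleigh quotient of the Riemannian Laplacian tends to $1/4$. Hence
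\[
\limsup_{l\to0}\lambda_k(X)\le\frac14\qquad\hbox{for every }k,
\]
and the lower bound in (\ref{gap}) cannot in general be made large by increasing $k$. Our constants are not effective, and we have not determined whether this lower bound can be taken independent of $V$.

\begin{thebibliography}{99}
\small

\bibitem{ADK} D. Abramovich, J. Denef and K. Karu, {\it Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).

\bibitem{ALT} K. Adiprasito, G. Liu and M. Temkin, {\it Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem{ACKPZ} P. \AA hag, U. Cegrell, S. Ko\l odziej, H.H. Pham and A. Zeriahi, {\it Partial pluricomplex energy and integrability exponents of plurisubharmonic functions}, Adv. Math. 222 (2009), arXiv:0804.3954.

\bibitem{AT} H. Alexander and B.A. Taylor, {\it Comparison of two capacities in $\CC^n$}, Math. Z. 186 (1984).

\bibitem{Au} T. Aubin, {\it \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

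\bibitem{BT} E. Bedford and B.A. Taylor, {\it A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem{BG} R. Berman and H. Guenancia, {\it K\"ahler-Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. 24 (2014).

\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, {\it On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Cao} J. Cao, {\it Asymptotics of small eigenvalues on degenerations of K\"ahler manifolds}, arXiv:2605.08023.

\bibitem{DY} X. Dai and K.-I. Yoshikawa, {\it Degeneration of Riemann surfaces and small eigenvalues of the Laplacian}, preprint (2025).

\bibitem{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, {\it The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017).

\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, {\it Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

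\bibitem{FL} W. Fulton and R. Lazarsfeld, {\it Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862 (1981).

\bibitem{Gr} M. Gromov, {\it K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem{HMX} C. Hacon, J. McKernan and C. Xu, {\it ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem{Iz} S. Izumi, {\it A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. 21 (1985).

\bibitem{JM} M. Jonsson and M. Musta\c t\u a, {\it Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem{Ko1} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{Ko2} J. Koll\'ar, {\it Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem{Kol} S. Ko\l odziej, {\it The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).

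\bibitem{Li} Y. Li, {\it Uniform Skoda integrability and Calabi-Yau degeneration}, Anal. PDE 17 (2024).

\bibitem{MS} J. Michael and L. Simon, {\it Sobolev and mean-value inequalities on generalized submanifolds of ${\mathbb R}^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{Ru} W.-D. Ruan, {\it Degeneration of K\"ahler-Einstein manifolds I: the normal crossing case}, Commun. Contemp. Math. 6 (2004).

\bibitem{SWY} R. Schoen, S. Wolpert and S.T. Yau, {\it Geometric bounds on the low eigenvalues of a compact surface}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{Sch} G. Schumacher, {\it Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).

\bibitem{So} J. Song, {\it Degeneration of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:1706.01518.

\bibitem{SSW} J. Song, J. Sturm and X. Wang, {\it Riemannian geometry of K\"ahler-Einstein currents III: compactness of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:2003.04709.

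\bibitem{ST} J. Song and G. Tian, {\it Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016).

\bibitem{Ta} R. Tang, {\it $L^\infty$-estimates of K\"ahler-Einstein potentials on stable varieties}, arXiv:2606.24481.

\bibitem{Ti} G. Tian, {\it Degeneration of K\"ahler-Einstein manifolds I}, Proc. Sympos. Pure Math. 54, Part 2 (1993).

\bibitem{Y1} S.T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{Y2} S.T. Yau, {\it A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).

\bibitem{Yo} K.-I. Yoshikawa, {\it Degeneration of algebraic manifolds and the spectrum of Laplacian}, Nagoya Math. J. 146 (1997).

\end{thebibliography}

\end{document}
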